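\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[mathscr]{euscript}
\usepackage[breaklinks]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\subset}{\subseteq}
\newcommand{\e}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[The approximation property of Lipschitz spaces]{On the approximation property of spaces of Lipschitz functions}
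\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every infinite dimensional Banach space $X$, the space $\Lip_0(X)$ of real-valued Lipschitz functions on $X$ fails the approximation property. This answers the question whether $\Lip_0(\ell_2)$ has the approximation property. The failure occurs at a polynomial rate: for every $m\in\N$ there are $m$ Lipschitz functions on $X$ such that any finite rank operator that fixes them has norm at least $m^{1/4-o(1)}$. We also show that for every $\alpha\in(0,1)$, the space of $\alpha$-H\"older functions on the unit ball of a Banach space $X$ has the approximation property if and only if $X$ is finite dimensional. The proof uses the magnification idea of Naor and Rabani to carry Davie's matrix into the Wasserstein $1$ space of a lattice.
\end{abstract}

\maketitle

\section{Introduction}

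All Banach spaces below are over the reals. Given a metric space $(M,d)$ with a base point $o$, let $\Lip_0(M)$ be the Banach space of Lipschitz functions $G:M\to\R$ with $G(o)=0$, normed by the Lipschitz constant. When $M$ is a Banach space the base point is the origin. The closed linear span of the point evaluations $\{\delta_x\}_{x\in M}$ in $\Lip_0(M)^*$ is the Lipschitz-free space $\F(M)$. It is a predual of $\Lip_0(M)$, and on finitely supported measures of total mass zero its norm is the Wasserstein $1$ norm.

A Banach space $Z$ has the \emph{approximation property} if for every compact $K\subset Z$ and every $\eta>0$ there is a finite rank operator $U:Z\to Z$ with $\sup_{z\in K}\|Uz-z\|_Z\le\eta$. If the norm of $U$ can be bounded independently of $K$ and $\eta$, then $Z$ has the \emph{bounded approximation property}. The first space without the approximation property was constructed by Enflo~\cite{Enf73}, and Szankowski~\cite{Sza81} proved that the space of bounded operators on $\ell_2$ is another example.

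Much is known about these properties for free spaces. Godefroy and Kalton~\cite{GK03} proved that $\F(X)$ has the bounded approximation property if and only if the Banach space $X$ does, and it was shown recently that the approximation property also passes from $X$ to $\F(X)$~\cite{AP26}. In the negative direction, there is a compact metric space whose free space fails the approximation property~\cite{GO14}, and a uniformly discrete one whose free space fails the bounded approximation property~\cite{Ope26}.

The space $\Lip_0(X)$ itself is understood far less well. By a theorem of Lindenstrauss~\cite{Lin64}, $X^*$ is complemented in $\Lip_0(X)$, so $\Lip_0(X)$ fails the approximation property whenever $X^*$ does. This says nothing about the most basic case, and it has been an open question whether $\Lip_0(\ell_2)$ has the approximation property. See~\cite{God15} for the surrounding circle of problems and~\cite{HR22} for an approach to this one. We are not aware of an earlier answer for any of the spaces $\ell_p$, $1\le p<\infty$. Here we answer the question for all infinite dimensional spaces at once.

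\begin{theorem}\label{thm:main}
If $X$ is an infinite dimensional Banach space, then $\Lip_0(X)$ fails the approximation property.
\end{theorem}

The natural way to attack Theorem~\ref{thm:main} for $X=\ell_2$ is to go one degree beyond linear functionals. The $2$-homogeneous polynomials on $\ell_2$ form a space that fails the approximation property, as a consequence of Szankowski's theorem~\cite{DM15}, and their restrictions to the unit ball are Lipschitz. It would therefore suffice to project onto them. However, H\'ajek and Russo~\cite{HR22} proved that no such bounded projection exists, for $\ell_2$ or for any other space of nontrivial type.

We do not look for a complemented subspace. Instead, we construct a nuclear representation of the zero operator on $\Lip_0(X)$ whose trace is not zero. We start from such a representation due to Davie~\cite{Dav73}, which converges at a polynomial rate. We then transplant it to $X$ by a nonlinear procedure that uses up only half of this rate. The procedure is modeled on the way Naor and Rabani~\cite{NR17} obtained lower bounds for the Lipschitz extension problem, as explained in Section~\ref{sec:magnification}.

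\subsection{H\"older functions}\label{sec:holder}

For $\alpha\in(0,1]$ let $\Lip_0^\alpha(M)$ denote the space $\Lip_0(M,d^\alpha)$ of $\alpha$-H\"older functions that vanish at the base point, and let $\|\cdot\|_{\Lip(\alpha)}$ denote its norm. Write $B_X$ for the closed unit ball of $X$. If $\alpha<1$ and $0<\dim X<\infty$, then $\Lip_0^\alpha(B_X)$ is isomorphic to $\ell_\infty$ (see~\cite{BFT69} and~\cite[Chapter~8]{Wea18}), so it has the approximation property. We prove the converse.

\begin{theorem}\label{thm:holder}
Let $X$ be a Banach space and $\alpha\in(0,1)$. Then $\Lip_0^\alpha(B_X)$ has the approximation property if and only if $X$ is finite dimensional.
\end{theorem}

Both theorems are consequences of the following statement.

\begin{theorem}\label{thm:trace}
For every $\alpha\in(0,1]$ and $\gamma\in(0,\alpha/4)$ there is $C=C(\alpha,\gamma)\in(0,\infty)$ with the following property. Let $X$ be an infinite dimensional Banach space, and let $M\subset X$ be a set with nonempty interior, with any base point. Write $Z=\Lip_0^\alpha(M)$. Then there exist $\{F_i\}_{i=1}^\infty\subset Z$ and $\{\nu_i\}_{i=1}^\infty\subset Z^*$ such that
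\begin{equation}\label{eq:decay}
\forall\, i\in\N,\qquad \|\nu_i\|_{Z^*}\|F_i\|_Z\le \frac{C}{i^{1+\gamma}},
\end{equation}
and
\begin{equation}\label{eq:zero operator}
\forall\, G\in Z,\qquad \sum_{i=1}^\infty \nu_i(G)F_i=0,
\end{equation}
yet
\begin{equation}\label{eq:trace}
\sum_{i=1}^\infty \nu_i(F_i)\ge\frac12.
\end{equation}
\end{theorem}

The passage from Theorem~\ref{thm:trace} to Theorems~\ref{thm:main} and~\ref{thm:holder} is Grothendieck's trace criterion~\cite{Gro55}. We recall the short argument, since it also gives a quantitative bound. Let $U=\sum_{k=1}^N\varphi_k(\cdot)G_k$ be a finite rank operator on $Z$, where $\varphi_k\in Z^*$ and $G_k\in Z$. By~\eqref{eq:zero operator},
$$
\sum_{i=1}^\infty\nu_i(UF_i)=\sum_{k=1}^N\varphi_k\Big(\sum_{i=1}^\infty\nu_i(G_k)F_i\Big)=0.
$$
Together with~\eqref{eq:trace}, this shows that
\begin{equation}\label{eq:finite rank}
\frac12\le\sum_{i=1}^\infty\|\nu_i\|_{Z^*}\|F_i-UF_i\|_Z.
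\end{equation}
By~\eqref{eq:decay} the set $K=\{0\}\cup\{i^{1+\gamma/2}\|\nu_i\|_{Z^*}F_i\}_{i=1}^\infty$ is compact. By~\eqref{eq:finite rank}, every finite rank operator $U$ satisfies
$$
\sup_{G\in K}\|UG-G\|_Z\ge\Big(2\sum_{i=1}^\infty i^{-1-\gamma/2}\Big)^{-1}.
$$
Hence $Z$ fails the approximation property. The choice $M=X$ and $\alpha=1$ gives Theorem~\ref{thm:main}, and the choice $M=B_X$ gives the remaining direction of Theorem~\ref{thm:holder}.

If $U$ fixes $F_1,\ldots,F_m$, then the right hand side of~\eqref{eq:finite rank} is at most $(1+\|U\|)C/(\gamma m^\gamma)$. We thus obtain the following estimate.

\begin{corollary}\label{cor:quantitative}
In the setting of Theorem~\ref{thm:trace}, for every $m\in\N$ there is a subspace of $\Lip_0^\alpha(M)$ of dimension at most $m$ such that every finite rank operator $U$ on $\Lip_0^\alpha(M)$ that acts as the identity on this subspace satisfies
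$$
\|U\|\ge\frac{\gamma}{2C}m^\gamma-1.
$$
\end{corollary}

\subsection{Compact Lipschitz maps and nets}

Every compact linear operator from $\ell_2$ to a Banach space is a norm limit of finite rank operators. Theorem~\ref{thm:main} shows that the Lipschitz analogue of this fact is false, for $\ell_2$ and for every other infinite dimensional domain.

\begin{corollary}\label{cor:compact}
For every infinite dimensional Banach space $X$ there are a Banach space $E$ and a Lipschitz map $\Phi:X\to E$ with the following properties. The set $\{(\Phi(x)-\Phi(y))/\|x-y\|_X:\ x\neq y\}$ is relatively compact in $E$, but $\Phi$ is not a limit in the Lipschitz norm of Lipschitz maps from $X$ to $E$ whose ranges lie in finite dimensional subspaces.
\end{corollary}

\begin{proof}
Since $\F(X)^*=\Lip_0(X)$ fails the approximation property, there is a compact operator $T$ from $\F(X)$ to some Banach space $E$ that is not a norm limit of finite rank operators~\cite[Theorem~1.e.5]{LT77}. Put $\Phi(x)=T\delta_x$. The difference quotients of $\Phi$ lie in $T(B_{\F(X)})$. Lipschitz maps from $X$ to $E$ that vanish at the origin correspond isometrically to operators from $\F(X)$ to $E$, and those with finite dimensional range correspond to finite rank operators.
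\end{proof}

Aliaga and Medina~\cite{AM26} proved that if $\mathscr N$ is a net in a Banach space $X$, then $\Lip_0(X)$ is isomorphic to a complemented subspace of $\Lip_0(\mathscr N)$. The approximation property passes to complemented subspaces. Consequently, $\Lip_0(\mathscr N)$ fails it for every net $\mathscr N$ in every infinite dimensional Banach space. In contrast, $\F(\mathscr N)$ always has the approximation property~\cite[Proposition~4.4]{Kal04}.

\subsection{Open questions}

The space $\Lip_0(\R)$ is isometric to $L_\infty(\R)$, so it has the approximation property. Our construction needs unboundedly many dimensions, and it does not address the following well-known problem.

\begin{question}
Does $\Lip_0(\R^d)$ have the approximation property when $d\ge2$?
\end{question}

By the Kadec$'$--Snobar theorem~\cite{KS71}, every $m$-dimensional subspace of a Banach space is the range of a projection of norm at most $\sqrt m$. So for $\alpha=1$, the supremum of the exponents $\gamma$ for which the conclusion of Corollary~\ref{cor:quantitative} holds lies between $1/4$ and $1/2$.

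\begin{question}
What is this supremum for $\Lip_0(\ell_2)$?
\end{question}

\section{Magnification}\label{sec:magnification}

This section describes where the construction comes from. It is informal, and none of it is used in the proof.

Naor and Rabani~\cite{NR17} magnify a subset of a metric space by adding a constant multiple of $r$ to the nonzero distances within it. One can think of this as attaching an edge of length $r$ to each of its points. Their Wasserstein $1$ norm is then comparable to a multiple of the total variation norm, so that an $\ell_1$ estimate can be used alongside the Lipschitz condition along short edges. The two estimates favor opposite choices of $r$, and their lower bound comes from balancing them. For H\"older maps they implement the idea with two copies of a hypercube that are joined by edges of length $r$, following Johnson, Lindenstrauss and Schechtman~\cite{JLS86}.

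We use the same device for a different purpose. Take a fine lattice $\Lambda\subset\R^n$, attach an edge of length $1$ to each of its points, and consider the corresponding elements of the free space,
$$
m_\omega=\delta_{(\omega,1)}-\delta_{(\omega,0)}\in\F(\R^n\times\R)\qquad(\omega\in\Lambda).
$$
They obey one estimate in total variation and one along short edges:
\begin{equation}\label{eq:two estimates}
\Big\|\sum_{\omega}c_\omega m_\omega\Big\|\le\sum_\omega|c_\omega|\qquad\mathrm{and}\qquad\|m_\omega-m_{\omega'}\|\le2\|\omega-\omega'\|_2.
\end{equation}
By the second estimate, an average of discrete derivatives of $\omega\mapsto m_\omega$ in the $i$th coordinate direction is a bounded functional $\nu_i$. Suppose that the average is taken over lattice points that are spread along a large portion of a subspace $W\subset\R^n$. By the first estimate, $\sum_iv_i\nu_i$ then nearly vanishes for $v\in W$. So we can impose prescribed linear relations on the functionals $\nu_i$.

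Now let $A$ be Davie's matrix, which has $A^2=0$ and trace $1$, and let $W$ be its range. If $F_i(z)=(Az)_i$, then formally $\sum_i\nu_i\otimes F_i=0$ and $\sum_i\nu_i(F_i)=1$. Up to logarithmic factors, the relevant blocks of $A$ have size $N\times N$ and entries of order $N^{-3/2}$. The linear function $F_i$ therefore has Lipschitz constant of order $1/N$, and each block contributes at least a constant to $\sum_i\|\nu_i\|\|F_i\|$. This series has to diverge, since $\ell_2$ has the approximation property.

However, $F_i$ only needs to be linear on the lattice points near $W$. If the mesh of the lattice is $\e$, then at a typical such point $|F_i|$ is of order $\e/N$. We will interpolate these values by a function whose gradient is of order $N^{-3/2}/\e$ within distance $1$ of the lattice, and then cut it off at that distance. The resulting Lipschitz constant is of order
$$
\frac{\e}{N}+\frac{1}{\e N^{3/2}}.
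$$
The two terms balance at $\e=N^{-1/4}$. The block then contributes $N^{-1/4}$, which is summable over dyadic $N$.

Some other ingredients have precedents as well. Lattices that carry both an $\ell_1$ and a Euclidean structure lead to the exponent $1/4$ in work of Kalton~\cite{Kal12} and of Mendel and Naor~\cite{MN13} on Lipschitz extension. Functions whose gradient is controlled by the distance to a given set appear in Naor's de-H\"oldering factorization~\cite{Nao26}. Averaged derivatives are used in~\cite{GK03} to lift a Banach space into its free space. Finally, our passage from finite dimensional pieces to a dual space along an ultrafilter follows Johnson~\cite{Joh72}.

\section{Proof of Theorem~\ref{thm:trace}}\label{sec:proof}

Fix $\alpha\in(0,1]$ and $\gamma\in(0,\alpha/4)$. Since $(2-\alpha)/4<1/2-\gamma$, we can fix $\beta$ such that
\begin{equation}\label{eq:beta}
\beta>\frac14\qquad\mathrm{and}\qquad\beta(2-\alpha)<\frac12-\gamma.
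\end{equation}
In particular $\beta<1/2$. Put
\begin{equation}\label{eq:eps}
\e_j\eqdef j^{-\beta}\in(0,1]\quad(j\in\N)\qquad\mathrm{and}\qquad\sigma\eqdef\Big(\sum_{j=1}^\infty\e_j^4\Big)^{\frac12}<\infty.
\end{equation}
We identify $\R^n$ with the sequences that are supported on $\{1,\ldots,n\}$, and we denote the coordinate vectors by $e_1,e_2,\ldots$.

\subsection{Davie's matrix}

The following lemma is due to Davie~\cite{Dav73}; see also~\cite[Section~2.d]{LT77}. We need real entries and finitely supported columns, so we include a proof.

\begin{lemma}\label{lem:davie}
There are a universal constant $K\in(0,\infty)$ and a real matrix $A=(a_{ij})_{i,j=1}^\infty$, each of whose columns is finitely supported, such that $A^2=0$, $\sum_{i=1}^\infty a_{ii}=1$, and
\begin{equation}\label{eq:davie}
\forall\, i,j\in\N,\qquad|a_{ij}|\le\frac{K\sqrt{\log(i+1)}}{i^{3/2}}.
\end{equation}
\end{lemma}

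\begin{proof}
For $k\ge0$ put $N_k=3\cdot2^k$, $E_k=\R^{N_k}$ and $H_k=\R^{2^k}$. Given $U_k\in SO(N_k)$, let $P_k:E_k\to H_{k+1}$ be given by its first $2^{k+1}$ rows, and let $Q_k:E_k\to H_k$ be given by its last $2^k$ rows. Also put $E_{-1}=\R$, let $P_{-1}:E_{-1}\to H_0$ be the identity, and let $Q_{-1}=0$. Whenever these maps are defined, $P_kP_k^*$ is the identity and $P_kQ_k^*=0$. For $k\ge0$, $Q_kQ_k^*$ is also the identity.

Consider the algebraic direct sums $E=\bigoplus_{k\ge-1}E_k$ and $H=\bigoplus_{k\ge0}H_k$. Define $V:E\to H$ and $T:H\to E$ by
$$
V|_{E_k}=P_k+Q_k\qquad\mathrm{and}\qquad T|_{H_k}=2^{-k}(P_{k-1}^*-Q_k^*).
$$
For $h\in H_k$ we have $VTh=2^{-k}(h-h)=0$. Hence $A\eqdef TV$ satisfies $A^2=0$. The matrix of $A$ is block tridiagonal, with $A_{-1,-1}=1$ and, for $k\ge0$,
$$
A_{k,k}=2^{-k}\Big(\frac12P_k^*P_k-Q_k^*Q_k\Big),\qquad A_{k-1,k}=2^{-k}P_{k-1}^*Q_k,\qquad A_{k,k-1}=-A_{k-1,k}^*.
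$$
For $k\ge0$ the trace of $A_{k,k}$ is $2^{-k}(2^k-2^k)=0$.

Now choose $\{U_k\}_{k\ge0}$ independently according to Haar measure. We have $2^kA_{k,k}=U_k^*\Delta_kU_k$, where $\Delta_k$ is a diagonal matrix of trace $0$ and norm $1$. So each entry of $2^kA_{k,k}$ is a function of $U_k$ that has mean zero and is $2$-Lipschitz in the Hilbert--Schmidt metric. Conditionally on $U_{k-1}$, the same is true of each entry of $2^kA_{k-1,k}$. By concentration of measure on $SO(N_k)$~\cite{GM83} (see~\cite[Chapter~5]{Mec19}), such a function exceeds $t$ in absolute value with probability at most $2e^{-cN_kt^2}$, where $c>0$ is universal. The two blocks have at most $2N_k^2$ entries in total. Take $t=K'\sqrt{(k+1)/N_k}$, with $K'$ a sufficiently large universal constant. A union bound shows that with positive probability, for all $k\ge0$, every entry of $A_{k,k}$, $A_{k-1,k}$ and $A_{k,k-1}$ has absolute value at most $K'\sqrt{k+1}\,2^{-3k/2}$.

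Enumerate the coordinates of $E_{-1},E_0,E_1,\ldots$ in this order. An index $i$ that belongs to $E_k$ with $k\ge0$ satisfies $2^{k+1}\le i\le6\cdot2^k$, and~\eqref{eq:davie} follows. In particular $\sum_ia_{ii}$ converges absolutely, and summing it block by block gives $1$.
\end{proof}

We will work with the conjugated matrix $B=(b_{ij})$, where $b_{ij}\eqdef a_{ij}\e_j/\e_i$. Its columns are finitely supported, so it acts on finitely supported sequences. It satisfies
\begin{equation}\label{eq:B}
B^2=0,\qquad\sum_{i=1}^\infty b_{ii}=1,\qquad|b_{ij}|\le\kappa_i\e_j,\qquad\mathrm{where}\qquad\kappa_i\eqdef Ki^{\beta-\frac32}\sqrt{\log(i+1)}.
\end{equation}
For a parameter $\tau\ge1$, write
\begin{equation}\label{eq:RL}
R_i\eqdef\big(\tau\sigma\sqrt{\log(i+1)}+1\big)\kappa_i\qquad\mathrm{and}\qquad L_i\eqdef R_i+3\pi\kappa_i.
\end{equation}
Because $\beta<1/2$, the sum $\sum_iL_i$ is at most $\tau$ times a finite constant that depends only on $\beta$. We can therefore fix $\tau=\tau(\beta)\ge1$ so large that
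\begin{equation}\label{eq:tau}
\frac{16}{4^{\tau^2}}\sum_{i=1}^\infty L_i\le\frac12.
\end{equation}

\subsection{Lipschitz functions that are linear on part of a lattice}

For $n\in\N$ define
$$
\Lambda_n\eqdef\prod_{j=1}^n\e_j\Z\subset\R^n\qquad\mathrm{and}\qquad S_n\eqdef\big\{\omega\in\Lambda_n:\ |(B\omega)_i|\le R_i\ \text{for all }i\in\N\big\}.
$$
Note that $0\in S_n$. We equip $\R^n$ and $\R^n\times\R$ with their Euclidean metrics.

\begin{lemma}\label{lem:functions}
For every $n\in\N$ there are functions $f_{n,i}:\R^n\times\R\to\R$, $i\in\N$, with the following properties.
\begin{enumerate}
\item[(a)] $f_{n,i}$ is $L_i$-Lipschitz and $|f_{n,i}|\le L_i$.
\item[(b)] $f_{n,i}(z,0)=0$ for every $z\in\R^n$, and $f_{n,i}(\omega,1)=(B\omega)_i$ for every $\omega\in S_n$.
\item[(c)] At every point $w\in\R^n\times\R$, the sequence $(f_{n,i}(w))_{i=1}^\infty$ is a linear combination of the first $n$ columns of $B$.
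\end{enumerate}
\end{lemma}

\begin{proof}
For $j\in\N$ and $s\in\R$ put
$$
\varrho_j(s)\eqdef s-\frac{\e_j}{2\pi}\sin\Big(\frac{2\pi s}{\e_j}\Big).
$$
Then $\varrho_j(s)=s$ for $s\in\e_j\Z$. Since $1-\cos t\le|t|$ for every $t\in\R$,
\begin{equation}\label{eq:flat}
0\le\varrho_j'(s)=1-\cos\Big(\frac{2\pi s}{\e_j}\Big)\le\frac{2\pi}{\e_j}\dist(s,\e_j\Z).
\end{equation}
Define $g_i:\R^n\to\R$ by $g_i(z)=\sum_{j=1}^nb_{ij}\varrho_j(z_j)$. Thus $g_i(\omega)=(B\omega)_i$ for $\omega\in\Lambda_n$. By~\eqref{eq:B} and~\eqref{eq:flat} we have $|\partial_jg_i(z)|\le2\pi\kappa_i\dist(z_j,\e_j\Z)$, and therefore
\begin{equation}\label{eq:gradient}
\forall\, z\in\R^n,\qquad\|\nabla g_i(z)\|_2\le2\pi\kappa_i\,\dist(z,\Lambda_n).
\end{equation}
Now set
$$
\chi(z,s)\eqdef\max\big\{0,1-\dist\big((z,s),S_n\times\{1\}\big)\big\}\qquad\mathrm{and}\qquad f_{n,i}(z,s)\eqdef\chi(z,s)g_i(z).
$$
The function $\chi$ vanishes on $\R^n\times\{0\}$ and equals $1$ on $S_n\times\{1\}$, which gives (b). Property (c) holds with the coefficients $\chi(z,s)\varrho_j(z_j)$, $j\le n$.

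To prove (a), suppose that $\chi(z,s)>0$, and choose $\omega\in S_n$ with $\|z-\omega\|_2<1$. By~\eqref{eq:gradient} we have $\|\nabla g_i(z)\|_2\le2\pi\kappa_i$. Integrating~\eqref{eq:gradient} along the segment from $\omega$ to $z$ gives
$$
|g_i(z)|\le|g_i(\omega)|+\pi\kappa_i\le R_i+\pi\kappa_i.
$$
Hence $|f_{n,i}|\le L_i$ everywhere. Since $\chi$ is $1$-Lipschitz and takes values in $[0,1]$, the product rule gives $\|\nabla f_{n,i}\|_2\le R_i+3\pi\kappa_i=L_i$ almost everywhere on $\{\chi>0\}$. The function $f_{n,i}$ is locally Lipschitz and vanishes on $\{\chi=0\}$, so its gradient vanishes almost everywhere on that set. It follows that $f_{n,i}$ is $L_i$-Lipschitz.
\end{proof}

\subsection{Averaged derivatives}

Let $J_n$ be the set of those $j\in\{1,\ldots,n\}$ for which the column $Be_j$ belongs to $\R^n$. Every $j\in\N$ lies in $J_n$ for all sufficiently large $n$.

\begin{lemma}\label{lem:measures}
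For every $n\in\N$ there are linear functionals $\mu_{n,1},\ldots,\mu_{n,n}$ on the space of all functions $u:\Lambda_n\to\R$, each of which is a finite linear combination of point evaluations, such that
\begin{equation}\label{eq:mu edges}
\forall\, i\in\{1,\ldots,n\},\qquad|\mu_{n,i}(u)|\le\frac1{\e_i}\sup_{\omega\in\Lambda_n}|u(\omega+\e_ie_i)-u(\omega)|,
\end{equation}
\begin{equation}\label{eq:mu relations}
\forall\, j\in J_n,\qquad\Big|\sum_{i=1}^nb_{ij}\mu_{n,i}(u)\Big|\le\frac2n\sup_{\omega\in\Lambda_n}|u(\omega)|,
\end{equation}
and, with $f_{n,i}$ as in Lemma~\ref{lem:functions},
\begin{equation}\label{eq:mu trace}
\forall\, i\in\{1,\ldots,n\},\qquad\big|\mu_{n,i}\big(f_{n,i}(\cdot,1)\big)-b_{ii}\big|\le\frac{16}{4^{\tau^2}}L_i.
\end{equation}
\end{lemma}

\begin{proof}
For $y\in\R^n$ let $\lfloor y\rfloor\in\Lambda_n$ be determined by $\lfloor y\rfloor_j\le y_j<\lfloor y\rfloor_j+\e_j$ for all $j\le n$. Let $\omega(y)\in\Lambda_n$ be the usual randomized rounding of $y$. That is, the coordinates of $\omega(y)$ are independent, $\omega(y)_j\in\{\lfloor y\rfloor_j,\lfloor y\rfloor_j+\e_j\}$, and $\E[\omega(y)]=y$. Let $\omega^i(y)$ be obtained from $\omega(y)$ by replacing its $i$th coordinate with $\lfloor y\rfloor_i$. For $u:\Lambda_n\to\R$ define
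$$
\widetilde u(y)\eqdef\E\big[u(\omega(y))\big]\qquad\mathrm{and}\qquad D_iu(y)\eqdef\frac1{\e_i}\E\big[u(\omega^i(y)+\e_ie_i)-u(\omega^i(y))\big].
$$
The function $\widetilde u$ is the multi-affine interpolation of $u$, so it is continuous. On each half-open box $\{y:\lfloor y\rfloor=\lambda\}$ it agrees with a polynomial whose $i$th partial derivative is $D_iu$. These boxes divide any line segment into finitely many intervals. Therefore,
\begin{equation}\label{eq:line}
\forall\, y,v\in\R^n,\qquad\widetilde u(y+nv)-\widetilde u(y)=\int_0^n\sum_{i=1}^nv_iD_iu(y+sv)\,ds.
\end{equation}

Let $\{\xi_j\}_{j\in J_n}$ be independent and uniformly distributed on $[0,n]$, and put
$$
Y\eqdef\sum_{j\in J_n}\xi_jBe_j\in\R^n\qquad\mathrm{and}\qquad\mu_{n,i}(u)\eqdef\E\big[D_iu(Y)\big].
$$
Since $Y$ is bounded, $\mu_{n,i}$ is a finite linear combination of point evaluations. The estimate~\eqref{eq:mu edges} is immediate. To prove~\eqref{eq:mu relations}, fix $j\in J_n$, write $v=Be_j$ and $Y'=Y-\xi_jv$, and condition on $Y'$. By~\eqref{eq:line},
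$$
\sum_{i=1}^nb_{ij}\mu_{n,i}(u)=\frac1n\E\big[\widetilde u(Y'+nv)-\widetilde u(Y')\big].
$$
This implies~\eqref{eq:mu relations}, because $\sup|\widetilde u|\le\sup|u|$.

It remains to prove~\eqref{eq:mu trace}. Write $\omega=\omega(Y)$ and $\omega^i=\omega^i(Y)$. Since $B^2=0$ we have $BY=0$, so
$$
\forall\, k\in\N,\qquad(B\omega)_k=\sum_{j=1}^nb_{kj}(\omega_j-Y_j).
$$
Conditionally on $Y$, the summands are independent and have mean zero. By~\eqref{eq:B}, the $j$th summand takes values in an interval of length at most $\kappa_k\e_j^2$. By Hoeffding's inequality~\cite{Hoe63} and~\eqref{eq:eps},
$$
\Prob\Big[|(B\omega)_k|>\tau\sigma\kappa_k\sqrt{\log(k+1)}\Big]\le\frac2{(k+1)^{2\tau^2}}\le\frac8{4^{\tau^2}(k+1)^2}.
$$
Recalling~\eqref{eq:RL}, it follows that the event
$$
\mathscr E\eqdef\big\{|(B\omega)_k|\le R_k-\kappa_k\ \text{for all }k\in\N\big\}
$$
has probability at least $1-8\cdot4^{-\tau^2}$.

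Each of the points $\omega^i$ and $\omega^i+\e_ie_i$ differs from $\omega$ by $0$ or by $\pm\e_ie_i$, and $|b_{ki}|\e_i\le\kappa_k$ for every $k$. So both points belong to $S_n$ when $\mathscr E$ occurs. Consider the random variable
$$
\Theta\eqdef\frac{f_{n,i}(\omega^i+\e_ie_i,1)-f_{n,i}(\omega^i,1)}{\e_i},
$$
whose expectation is $\mu_{n,i}(f_{n,i}(\cdot,1))$. By Lemma~\ref{lem:functions}(b), $\Theta=b_{ii}$ on $\mathscr E$. By Lemma~\ref{lem:functions}(a) we always have $|\Theta|\le L_i$, and also $|b_{ii}|\le\kappa_i\le L_i$. Hence $|\E[\Theta]-b_{ii}|\le2L_i(1-\Prob[\mathscr E])$, which gives~\eqref{eq:mu trace}.
\end{proof}

\subsection{A nuclear representation of the zero operator}

The estimate~\eqref{eq:mu edges} involves only the lengths of coordinate steps, while Lemma~\ref{lem:functions} is Euclidean. This is why the following standard consequence of Dvoretzky's theorem is all that we need to know about $X$.

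\begin{lemma}\label{lem:dvoretzky}
Let $X$ be an infinite dimensional Banach space and $N\in\N$. There are linear maps $p:\R^N\to X$ and $q:X\to\ell_2^N$ such that $qp$ is the identity, $\|q\|\le1$, and $\|pe_j\|_X\le2$ for all $j\le N$.
\end{lemma}

\begin{proof}
By Dvoretzky's theorem~\cite{Dvo61} applied to $X^*$, there is a linear map $w:\ell_2^N\to X^*$ with $\frac23\|a\|_2\le\|wa\|_{X^*}\le\|a\|_2$ for all $a\in\ell_2^N$. Define $q$ by $\langle qx,a\rangle=(wa)(x)$. Then $q^*=w$, so $\|q\|\le1$, and by the Hahn--Banach theorem $q(2B_X)$ contains the unit ball of $\ell_2^N$. Choose $pe_j\in2B_X$ with $q(pe_j)=e_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
For each $n\in\N$ let $p_n:\R^n\times\R\to X$ and $q_n:X\to\R^n\times\R$ be given by Lemma~\ref{lem:dvoretzky} with $N=n+1$. Let $\Omega_n\subset\Lambda_n$ be a finite set such that $\mu_{n,1}(u),\ldots,\mu_{n,n}(u)$ depend only on the restriction of $u$ to $\Omega_n$. Choose $t_n>0$ with $p_n(\Omega_n\times\{0,1\})\subset t_nB_X$.

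Since $M$ has nonempty interior, there are pairwise disjoint closed balls $x_n+r_nB_X$, $n\in\N$, of positive radii, that are contained in $M$ and do not contain its base point. Put $s_n=r_n/(t_n+1)$.

\medskip
\noindent{\bf The functions.} Let $\zeta_n:X\to[0,1]$ be a $1$-Lipschitz function that equals $1$ on $t_nB_X$ and vanishes outside $(t_n+1)B_X$. Define $\phi_{n,i}=\zeta_n\cdot(f_{n,i}\circ q_n)$. By Lemma~\ref{lem:functions}(a), $\phi_{n,i}$ is $2L_i$-Lipschitz and bounded by $L_i$. Hence,
$$
\forall\, x,y\in X,\qquad|\phi_{n,i}(x)-\phi_{n,i}(y)|\le2L_i\min\{1,\|x-y\|_X\}\le2L_i\|x-y\|_X^\alpha.
$$
For $x\in M$ set
\begin{equation}\label{eq:def F}
F_i(x)\eqdef\sum_{n=1}^\infty s_n^\alpha\,\phi_{n,i}\Big(\frac{x-x_n}{s_n}\Big).
\end{equation}
The $n$th summand vanishes outside $x_n+r_nB_X$, and it is $\alpha$-H\"older with constant $2L_i$. For any $x,y\in M$, at most two of the summands are nonzero at $x$ or at $y$. Therefore $F_i\in Z$ and
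\begin{equation}\label{eq:F norm}
\|F_i\|_Z\le4L_i.
\end{equation}

\medskip
\noindent{\bf The functionals.} Given $G\in Z$, extend it to $X$ without increasing its $\alpha$-H\"older constant, which is possible by McShane's theorem. Define $u_n^G:\Lambda_n\to\R$ by
$$
u_n^G(\omega)\eqdef\frac{G\big(x_n+s_np_n(\omega,1)\big)-G\big(x_n+s_np_n(\omega,0)\big)}{s_n^\alpha}.
$$
If $\omega\in\Omega_n$, then both of the points that appear here lie in $M$. So for $i\le n$ the number $\mu_{n,i}(u_n^G)$ does not depend on the extension, and it is linear in $G$. The map $p_n$ sends each coordinate vector to a vector of norm at most $2$. This gives the counterpart of~\eqref{eq:two estimates}: for all $\omega\in\Lambda_n$ and $i\le n$,
\begin{equation}\label{eq:u estimates}
|u_n^G(\omega)|\le2\|G\|_Z\qquad\mathrm{and}\qquad|u_n^G(\omega+\e_ie_i)-u_n^G(\omega)|\le4\e_i^\alpha\|G\|_Z.
\end{equation}
By~\eqref{eq:mu edges} and the second inequality in~\eqref{eq:u estimates}, $|\mu_{n,i}(u_n^G)|\le4\e_i^{\alpha-1}\|G\|_Z$ for every $n\ge i$. Fix a free ultrafilter $\mathscr U$ on $\N$ and define
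$$
\nu_i(G)\eqdef\lim_{n\to\mathscr U}\mu_{n,i}(u_n^G).
$$
Then $\nu_i\in Z^*$ and $\|\nu_i\|_{Z^*}\le4\e_i^{\alpha-1}$.

\medskip
\noindent{\bf Proof of~\eqref{eq:decay}.} By~\eqref{eq:F norm}, \eqref{eq:RL} and~\eqref{eq:B}, there is a constant $C'$ that depends only on $\beta$ such that
$$
\|\nu_i\|_{Z^*}\|F_i\|_Z\le16L_i\e_i^{\alpha-1}\le C'i^{\beta(2-\alpha)-\frac32}\log(i+1).
$$
By~\eqref{eq:beta}, the exponent of $i$ is strictly smaller than $-1-\gamma$. This proves~\eqref{eq:decay}.

\medskip
\noindent{\bf Proof of~\eqref{eq:zero operator}.} Fix $G\in Z$ and $j\in\N$. For all sufficiently large $n$ we have $j\in J_n$. For such $n$, \eqref{eq:mu relations} and the first inequality in~\eqref{eq:u estimates} give
$$
\Big|\sum_{i=1}^nb_{ij}\mu_{n,i}(u_n^G)\Big|\le\frac4n\|G\|_Z.
$$
The $j$th column of $B$ is finitely supported, so we may pass to the limit along $\mathscr U$ term by term. We obtain
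\begin{equation}\label{eq:relations}
\forall\, j\in\N,\qquad\sum_{i=1}^\infty b_{ij}\nu_i(G)=0.
\end{equation}
Now fix $x\in M$. It belongs to at most one of the balls $x_n+r_nB_X$. By~\eqref{eq:def F} and Lemma~\ref{lem:functions}(c), the sequence $(F_i(x))_{i=1}^\infty$ is therefore a finite linear combination of columns of $B$. Hence $\sum_i\nu_i(G)F_i(x)=0$, by~\eqref{eq:relations}. The series $\sum_i\nu_i(G)F_i$ converges in $Z$ by~\eqref{eq:decay}, and we have just seen that its sum vanishes at every point of $M$.

\medskip
\noindent{\bf Proof of~\eqref{eq:trace}.} Let $n\ge i$ and $\omega\in\Omega_n$. For $s\in\{0,1\}$ we have $\zeta_n(p_n(\omega,s))=1$ and $q_np_n(\omega,s)=(\omega,s)$. By~\eqref{eq:def F} and Lemma~\ref{lem:functions}(b),
$$
u_n^{F_i}(\omega)=f_{n,i}(\omega,1)-f_{n,i}(\omega,0)=f_{n,i}(\omega,1).
$$
Consequently $\mu_{n,i}(u_n^{F_i})=\mu_{n,i}(f_{n,i}(\cdot,1))$. By~\eqref{eq:mu trace} it follows that $|\nu_i(F_i)-b_{ii}|\le16\cdot4^{-\tau^2}L_i$ for every $i\in\N$. Summing over $i$ and using~\eqref{eq:B} and~\eqref{eq:tau}, we conclude that
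\[
\sum_{i=1}^\infty\nu_i(F_i)\ge\sum_{i=1}^\infty b_{ii}-\frac{16}{4^{\tau^2}}\sum_{i=1}^\infty L_i\ge\frac12.\qedhere
\]
\end{proof}

\begin{remark}
The limit along $\mathscr U$ cannot be avoided. Take $M=X=\ell_2$ and $\alpha=1$. Each of the functionals $G\mapsto\mu_{n,i}(u_n^G)$ belongs to $\F(\ell_2)$, and $\F(\ell_2)$ has the approximation property~\cite{GK03}. By Grothendieck's criterion, \eqref{eq:decay}, \eqref{eq:zero operator} and~\eqref{eq:trace} therefore cannot hold simultaneously with $\{\nu_i\}_{i=1}^\infty\subset\F(\ell_2)$.
\end{remark}

\end{document}
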